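\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,dsfont}
\usepackage[inline]{enumitem}

\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Consequence}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\one}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the pairing gap of a Fermi gas with contact interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spin-$1/2$ fermions in three dimensions with a contact interaction of scattering length $a>0$, obtained as the zero-range limit of a lattice potential. We prove that at low density the many-body system has a pairing gap of order $a^{-2}$, uniformly in the volume and the particle number. In particular, a weak Zeeman field does not polarize the ground state. We also show that the one-particle density matrix decays faster than any power, so that there is no Fermi surface. No mean-field approximation is made.
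\end{abstract}

\section{Introduction}

In a cold Fermi gas the range of the forces is much smaller than both the particle distance and the scattering length $a$. Such gases are therefore described by contact interactions. For two particles the passage from short-range potentials to a contact interaction is well understood \cite{AGHH}. Br\"aunlich, Hainzl and Seiringer \cite{BHS} extended it to potentials with a strong repulsive core, motivated by the use of contact interactions in the BCS theory of cold gases.

The central prediction of that theory is a \emph{pairing gap}: a fermion without a partner costs an energy which stays positive in the thermodynamic limit. In Leggett's description of the BCS--BEC crossover \cite{Leggett} this energy is exponentially small for weak attraction. For $a>0$ and low density it approaches half the binding energy of a pair. Much is known within the BCS approximation; see \cite{HS} for the regime of tightly bound pairs. Here we ask whether the many-body Hamiltonian itself has such a gap.

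Rigorous work on this Hamiltonian has concentrated on semiboundedness, which was shown for $N+1$ particles in \cite{CDFMT,MS1} and for $2+2$ particles in \cite{MS2}, under conditions on the mass ratio. For the attractive Hubbard model, Lieb's reflection positivity \cite{Lieb} shows that the gap is nonnegative (cf.\ \cite{TT}) and bounds the spin susceptibility \cite{KK}, but it gives no lower bound on the gap that is uniform in the volume. The stability theorems for fermionic gaps \cite{DS,Hastings} need an unperturbed system that is gapped in every sector, whereas a gas of pairs is expected to carry sound. Finally, low-density expansions such as \cite{LSS,GHNS}, and results on the formation of atoms such as \cite{Fefferman}, have errors proportional to the volume. They cannot detect a single unpaired particle.

Let $E(N,M)$ be the ground state energy of $N$ particles of spin up and $M$ particles of spin down in a cube of side $L$. We shall prove that, in the zero-range limit,
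$$
E(N,M)\ \geq\ \tfrac12E(N,N)+\tfrac12E(M,M)+\frac{c}{a^2}\,|N-M|
$$
whenever $N,M\leq\delta (L/a)^3$, with universal constants $c,\delta>0$. This is the BEC side of the crossover. Our method says nothing about unitarity or about $a<0$, and we do not address long-range order.

The difficulty is to find the unpaired particle. A large system contains arbitrarily many pairs that are momentarily stretched, and locally their members look unpaired. We separate these from a true excess of spin by a partition of unity whose localization error does not grow with the volume. The second ingredient is an exact representation of the energy as a sum of squares, which yields estimates that are uniform in the range of the potential.

\section{Main Results}
\label{sec:results}

We use units with $\hbar=2m=1$ and the standard lattice regularization of the contact interaction \cite{WC}. The particles move on $\ell\Z^3$. We write $\int\dd x=\ell^3\sum_x$, and $\int\dd k$ denotes $(2\pi)^{-3}$ times the integral over $[-\pi/\ell,\pi/\ell]^3$. The lattice Laplacian $-\Delta_\ell$ has the symbol $\omega(k)=2\ell^{-2}\sum_{i=1}^3(1-\cos\ell k_i)$, which satisfies $4k^2/\pi^2\leq\omega(k)\leq k^2$. For $a>0$ let
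\begin{equation}\label{eq:V}
\eps(k)=\omega(k)+a^{-2},\qquad \frac1{g}=\int\frac{\dd k}{2\eps(k)},\qquad V_\ell(x)=-g\,\ell^{-3}\,\one(x=0).
\end{equation}
With this choice two particles bind with energy $-2/a^2$. Their scattering length $a_\ell$ is given by $(8\pi a_\ell)^{-1}=\int(\frac1{2\omega}-\frac1{2\eps})\dd k$ and tends to $a$ as $\ell\to0$. The Hamiltonian
\begin{equation}\label{eq:H}
H_\ell=-\sum_k\Delta_{\ell,k}+\sum_{i\ {\rm up}}\ \sum_{j\ {\rm down}}V_\ell(x_i-x_j)
\end{equation}
acts on functions that are antisymmetric in the positions of each species. We denote by $E_\ell(N,M)$ its ground state energy for $N$ up and $M$ down particles confined to $\Omega=[0,L]^3$, i.e., for wave functions that vanish when a particle is outside $\Omega$.

\begin{theorem}\label{thm:gap}
There are universal constants $c,\delta>0$ with the following property. Let $a,L>0$ and $0\leq M\leq N\leq\delta(L/a)^3$. Then
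\begin{equation}\label{eq:gap1}
\liminf_{\ell\to0}\Big[E_\ell(N,M)-\tfrac12E_\ell(N,N)-\tfrac12E_\ell(M,M)\Big]\geq\frac c{a^2}(N-M).
\end{equation}
If $N+M=2n$ is even, then also
\begin{equation}\label{eq:gap2}
\liminf_{\ell\to0}\big[E_\ell(N,M)-E_\ell(n,n)\big]\geq\frac c{a^2}(N-M).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:decay}
Let $M=N\leq\delta(L/a)^3$, and let $0\leq\gamma_\ell\leq1$ be the one-particle density matrix of one species in a ground state. There is a universal constant $C$ such that, for any two cubes $Q,Q'$ of side $a$,
\begin{equation}\label{eq:decay}
\limsup_{\ell\to0}\|\one_Q\,\gamma_\ell\,\one_{Q'}\|\leq C\exp\Big(-\big(\dist(Q,Q')/a\big)^{1/16}\Big).
\end{equation}
\end{theorem}

\begin{remark}
For $N=M+1$ the left side of \eqref{eq:gap1} is the odd-even staggering of the energy, which is the usual definition of the pairing gap at fixed particle number \cite{CCPS}. The case $N=1$, $M=0$, $L\to\infty$ shows that $c\leq1$, so the order $a^{-2}$ is optimal. BCS theory predicts that $c$ can be taken close to $1$ for small $\delta$. Our constant is much smaller.
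\end{remark}

\begin{remark}
Inequality \eqref{eq:gap2} is a spin gap. If a Zeeman term $-B(N-M)$ with $|B|<c/a^2$ is added at fixed even particle number, the ground state stays exactly unpolarized. A translation invariant operator obeying the bound \eqref{eq:decay} has bounded iterated commutators with $x$, and hence a smooth symbol. In this sense Theorem~\ref{thm:decay} excludes a Fermi surface in the thermodynamic limit.
\end{remark}

\begin{remark}
The limit $\ell\to0$ is taken first, at fixed $N$, $M$ and $L$, as is appropriate for a contact interaction. The energies stay bounded in this limit, by Lemma~\ref{lem:sos} below and since $V_\ell\leq0$. The theorems apply to all their limit points, and we do not need to know that the limit is unique.
\end{remark}

Our starting point is an identity on the infinite lattice. Let $\cN$ be the particle number and
$$K=H_\ell+a^{-2}\cN ,$$
so that a bound pair at rest has zero energy. Let $\sa(x)$ and $\sfb(x)$ annihilate an up and a down particle, with $\{\sa(x),\sa^*(y)\}=\ell^{-3}\one(x=y)$. For a function $G$ of $\eps$ we write $G(x-y)$ for the kernel of the corresponding Fourier multiplier, and we put $\sa_G(x)=\int G(x-y)\sa(y)\dd y$, and likewise $\sfb_G(x)$. These operators have norm $\|G\|_2=(\int|G|^2\dd k)^{1/2}$. For a family of vectors $\xi_x$ we write $\|\xi\|^2=\int\|\xi_x\|^2\dd x$. Arguments that are omitted are all equal to $x$. The \emph{contact amplitude} of a state $\Psi$ with finitely many particles is
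$$\eta_x=g\,\sfb(x)\sa(x)\Psi .$$

\begin{lemma}\label{lem:sos}
With $p_\tau=\eps^{1/2+i\tau}$ and $q_\tau=\frac12\eps^{-1/2-i\tau}$,
\begin{equation}\label{eq:sos}
\langle\Psi|K\Psi\rangle=\int_\R\Big(\|\sa_{p_\tau}\Psi-\sfb_{q_\tau}^*\eta\|^2+\|\sfb_{p_\tau}\Psi+\sa_{q_\tau}^*\eta\|^2+\|\sa_{q_\tau}\eta\|^2+\|\sfb_{q_\tau}\eta\|^2\Big)\frac{\dd\tau}{\cosh\pi\tau}.
\end{equation}
In particular, $K\geq0$.
\end{lemma}

\begin{proof}
We expand the squares and use $\int\ee^{is\tau}(\cosh\pi\tau)^{-1}\dd\tau=1/\cosh(s/2)$. The terms without $\eta$ give the second quantization of $\eps$. By the anticommutation relations, the terms quadratic in $\eta$ add up to $2\|q_\tau\|_2^2\|\eta\|^2=\|\eta\|^2/g$. The cross terms are
$$-2\Re\big\langle\eta\big|(\sfb_{q_\tau}\sa_{p_\tau}+\sfb_{p_\tau}\sa_{q_\tau})\Psi\big\rangle .$$
If $k$ and $k'$ are the momenta of the two annihilated particles, the $\tau$-integration produces the multiplier
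$$\frac{\eps(k)}{\eps(k)+\eps(k')}+\frac{\eps(k')}{\eps(k)+\eps(k')}=1 .$$
Hence the cross terms give $-2\|\eta\|^2/g$. The remaining $-\|\eta\|^2/g=-g\|\sfb\sa\Psi\|^2$ is the interaction energy.
\end{proof}

This identity was suggested by Lieb's positivity \cite{Lieb}, applied to the BCS state with pair wave function $1/\eps$. Completing squares with the help of anticommutators is also the method of \cite{GHNS} for repulsive gases.

All four squares in \eqref{eq:sos} are controlled by the energy. This forces $\eta_x$ to vary slowly, and it keeps other particles away from a pair in contact. For a set $U\subset\R^3$, let $\Pi_U(x)$ be the projection onto configurations with at least one up particle in $x+U$. We write $\Pi_r$ if $U$ is the closed ball of radius $r$ about the origin.

\begin{corollary}\label{cor:eta}
There are universal constants $0<r_0\leq1$ and $C$ such that, for $a=1$, $\ell\leq r\leq r_0$ and $h\in\ell\Z^3$ with $|h|\leq r$,
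\begin{equation}\label{eq:eta}
\|\eta_{\cdot+h}-\eta\|^2+\|\Pi_r\eta\|^2\leq Cr\,\langle\Psi|K\Psi\rangle .
\end{equation}
\end{corollary}

From this we obtain two bounds on multiplication operators. Let $D_k$ be the distance from particle $k$ to the second nearest other particl, regardless of spin, with $D_k=\infty$ if there is none. Let $\mathcal T(r)$ be the number of particles with $D_k\leq r$. Let $\mathcal L(r)$ be the number of particles that have no particle of the opposite spin within distance $r$.

\begin{corollary}\label{cor:count}
For $a=1$ and $\ell\leq r_0/4$, and for all particle numbers,
\begin{enumerate}[label=(\roman*)]
\item $\mathcal T(r)\leq C(r^{6/5}+r^3)K$ for $r>0$,
\item $\mathcal L(r)\leq C(K+r^{-16}\cN)$ for $r\geq1$.
\end{enumerate}
\end{corollary}

Both consequences are proved in Section~\ref{sec:cons}.

\section{Proof of Theorem~\ref{thm:gap}}
\label{sec:gap}

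By scaling we may take $a=1$, and we assume $\ell\leq r_0/4$. Let $R$ be a large integer. It will be given a universal value below, and until then the constants $c,C>0$ do not depend on it. For a set $A$ of particles let $S(A)$ be the number of up particles minus the number of down particles. We call $A$ \emph{charged} if $S(A)\neq0$, and we write $S$ for the value on the whole system. Put
\begin{equation}\label{eq:sharp}
K^\sharp=K-R^{-16}\cN-R^{-4}|S| .
\end{equation}
Let $\Phi(n,m)$ be the ground state energy of $K^\sharp$ for $n$ up and $m$ down particles in $\Omega$, and let
$$\Phi_*=\min\{\Phi(n,m):n\leq N,\ m\leq M\}.$$
Unless stated otherwise, states belong to one of these sectors and are supported in $\Omega$. Our main task is to show that the minimum can only be attained at $n=m$.

We shall use the IMS formula \cite{CFKS} in its lattice form. For a finite family $\chi=(\chi_\nu)$ of real functions of the configuration $X=(x_k)$,
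\begin{equation}\label{eq:ims}
\sum_\nu\langle\chi_\nu\Psi|K\chi_\nu\Psi\rangle\leq\Re\big\langle|\chi|^2\Psi\big|K\Psi\big\rangle+\langle\Psi|\cI_\chi\Psi\rangle,\qquad
\cI_\chi(X)=\frac1{2\ell^2}\sum_{X'}|\chi(X)-\chi(X')|^2 .
\end{equation}
Here $X'$ arises from $X$ by moving one particle by one lattice step. Only configurations in which no two particles of equal spin coincide have to be considered. In these configurations $D_k\geq\ell$.

Call a particle \emph{lonely} if it is counted by $\mathcal L(R/6)$, and set
\begin{equation}\label{eq:v}
v_k=\frac{\one(D_k\leq5R)}{R^2D_k}+\frac{\one(D_k\leq22R^2)}{R^6}+\frac{\one(D_k\leq R^5)}{R^{15}}+\one(k\text{ is lonely}).
\end{equation}
This quantity depends only on the particles within distance $R^5$ of $x_k$. Since
$$\sum_k D_k^{-1}\one(D_k\leq5R)=\frac{\mathcal T(5R)}{5R}+\int_0^{5R}\mathcal T(r)\frac{\dd r}{r^2},$$
Consequence~\ref{cor:count} gives $\sum_kv_k\leq C(K+R^{-16}\cN)$.

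Call particle $k$ \emph{irregular} if it is lonely or if $D_k\leq R$. In that case $v_k\geq R^{-3}$. Every other particle has a unique partner of the opposite spin within distance $R/6$, and no two of them have the same partner. Therefore
\begin{equation}\label{eq:irr}
\text{a set $A$ at distance $>R$ from the rest contains at least $|S(A)|$ irregular particles.}
\end{equation}
In particular $|S|\leq R^3\sum_kv_k$. For large $R$ we conclude that, on the infinite lattice and for all particle numbers,
\begin{equation}\label{eq:vac}
K^\sharp\geq c\sum_kv_k-CR^{-16}\cN .
\end{equation}

The error in \eqref{eq:vac} is extensive. The following lemma is a local version in which the energy is measured from $\Phi_*$ and the error does not depend on the size of the system.

\begin{lemma}\label{lem:remove}
Let $z\in\R^3$ and $w_k=\exp(-|x_k-z|/R^9)$. For large $R$,
\begin{equation}\label{eq:local}
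K^\sharp\geq\Phi_*+c\sum_kw_kv_k-CR^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
We split off a random set $A$ of particles near $z$, taking care never to separate two particles in contact. Let $d_k=\min\{D_k,R\}$ and $\vartheta(u)=\frac\pi2\min\{1,u_+\}$. Choose a radius $s>0$ from the exponential distribution with mean $R^9$. Given $s$, we independently \emph{mark} each particle $k$ with probability $\sin^2\vartheta_k$, and \emph{link} each down particle $j$ to each up particle $i$ with probability $\sin^2\vartheta_{ij}$, where
$$
\vartheta_k=\vartheta\Big(\frac{s-|x_k-z|}{R^6d_k}\Big),\qquad \vartheta_{ij}=\vartheta\Big(2-\frac{4|x_i-x_j|}{d_j}\Big).
$$
For given $j$ at most one $\vartheta_{ij}$ is nonzero. If $j$ is linked to $i$, it belongs to $A$ if and only if $i$ is marked. Every other particle belongs to $A$ if and only if it is marked itself. Let $\chi_A(X)^2$ be the probability of obtaining $A$, with $\chi_A\geq0$. Then $\sum_A\chi_A^2=1$.

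Two particles on the same site are always linked, so $K=K_A+K_{A^c}$ on $\chi_A\Psi$. This function is antisymmetric in each species within $A$ and within $A^c$. Also $|S|\leq|S(A)|+|S(A^c)|$. We may therefore bound the energy of $A^c$ from below by $\Phi_*$, and that of $A$ by \eqref{eq:vac}.

If $s\geq|x_k-z|+R^9$, which has probability $w_k/\ee$, then all particles within distance $R^5$ of $x_k$ lie in $A$, and $v_k$ has the same value in $A$ as in $X$. On the other hand, $k\in A$ requires $s>|x_k-z|-R$, which has probability at most $\ee w_k$. Hence \eqref{eq:ims} gives
\begin{equation}\label{eq:split}
K^\sharp\geq\Phi_*+\sum_kw_k\big(cv_k-CR^{-16}\big)-\cI_\chi .
\end{equation}
We claim that
\begin{equation}\label{eq:Ibound}
\cI_\chi\leq C\sum_kw_k\big(R^{-1}v_k+R^{-16}\big).
\end{equation}

Let $X'$ arise from $X$ by moving particle $k$, and let primes refer to $X'$. The quantity $|\chi(X)-\chi(X')|^2$ is the squared Hellinger distance of two probability distributions. It is jointly convex, it is subadditive for products, and it does not increase when the same map is applied to both distributions. For fixed $s$, a link between $i$ and $j$ can be ignored if, for $X$ as well as for $X'$, the marks of $i$ and $j$ agree with probability one. Thus
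\begin{equation}\label{eq:hell}
|\chi(X)-\chi(X')|^2\leq\mathbb E_s\Big[\sum_j(\vartheta_j-\vartheta_j')^2+{\sum_{i,j}}'(\vartheta_{ij}-\vartheta_{ij}')^2\Big],
\end{equation}
where the last sum runs over the links that cannot be ignored.

For all $j$ we have $|d_j-d_j'|\leq\ell\leq\min\{d_j,d_j'\}$. If an index $j\neq k$ contributes to \eqref{eq:hell}, then $|x_j-x_k|\leq d_j$ holds in $X$ or in $X'$. There are at most $C$ such $j$. Indeed, a cone with apex $x_k$ and angular diameter less than $\pi/3$ cannot contain three of them away from its apex, since the farthest would have the other two at a distance less than $|x_j-x_k|\leq D_j$. Moreover, $D_k\leq D_j+|x_j-x_k|$ shows that $d_k\leq4d_j$ for these $j$.

For each contributing $j$, including $j=k$, at most three of the angles $\vartheta_j,\vartheta_{ij}$ change, each by at most $C\ell/d_j$. They enter \eqref{eq:hell} only if
$$\big|s-|x_j-z|\big|\leq CR^6d_j .$$
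For the links this uses $d_i\leq d_j+|x_i-x_j|\leq Cd_j$. This range of $s$ has probability at most $CR^{-3}d_jw_k$.

If $D_k\leq5R$, it follows that \eqref{eq:hell} is at most $C\ell^2R^{-3}w_k/D_k\leq C\ell^2R^{-1}w_kv_k$. If $D_k>5R$, then $d_j=d_j'=R$ for all contributing $j$. Among the marks only $\vartheta_k$ changes, by at most $C\ell R^{-7}$, and this contributes at most $C\ell^2R^{-16}w_k$. A link can change only if $k$ is one of its ends and its length lies between $R/4-\ell$ and $R/2+\ell$. Then $k$ is lonely, and the link contributes at most $C\ell^2R^{-4}w_kv_k$. This proves \eqref{eq:Ibound}.

Finally, a ball of diameter $R^5$ contains at most two particles with $D_k>R^5$. The sum of $w_k$ over these particles is therefore at most $C(R^9/R^5)^3$, and
$$R^{-16}\sum_kw_k\leq R^{-1}\sum_kw_kv_k+CR^{-4}.$$
Together with \eqref{eq:split} and \eqref{eq:Ibound} this gives \eqref{eq:local}.
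\end{proof}

By Lemma~\ref{lem:remove}, an irregular particle near a \emph{given} point costs an energy $cR^{-3}$. We now have to select such a point as a slowly varying function of $X$. Let
$$t_j=2^jR^2,\qquad \rho_j=100R^5(4\cdot10^4)^j,\qquad Z_j=\tfrac1{10}\rho_j\Z^3 .$$
Below, configurations range over $\R^{3(n+m)}$ with the Euclidean distance, and $B(z,\rho)$ is an open ball in $\R^3$. A \emph{family of detectors of level $j$} is a family $(f_z)_{z\in Z_j}$ of nonnegative functions of $X$ with the following properties. Each $f_z$ has Lipschitz constant at most $1$ and is symmetric within each species. It depends only on the particles in $B(z,\rho_j)$, and it vanishes if that ball is empty.

At level $0$ we use the functions
$$
u_A=\tfrac12\dist(A,A^c)-t_0\quad(A\text{ charged}),\qquad
\tilde u_A=11t_0-\tfrac12\max_{k\in A}D_k\quad(|A|=R^3),
$$
and we define
\begin{equation}\label{eq:f0}
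f^0_z=\max\Big(\min\big\{u,\ \tfrac12\rho_0-\max_{k\in A}|x_k-z|,\ 3t_0\big\}\Big)_+ .
\end{equation}
The outer maximum is over all these sets $A$, with $u=u_A$ or $u=\tilde u_A$, respectively. This is a family of detectors. It has two further properties. To state them, join two particles if their distance is less than $8t_0$, and call the connected components \emph{clusters}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If the cluster of particle $k$ is charged or has at least $R^3$ members, then $f_z^0=3t_0$ for a point $z\in Z_0$ nearest to $x_k$.
\item\label{D2} If $f^0_z>0$, then $\sum_kw_kv_k\geq\frac12R^{-3}$.
\end{enumerate}
To see \ref{D1}, let $A$ be the cluster itself if it has fewer than $R^3$ members. Otherwise let $A$ be a connected subset of $R^3$ particles containing $k$; each of them has $D_i\leq16t_0$. In both cases $A\subset B(z,17R^5)$. For \ref{D2}, note that $B(z,\rho_0/2)$ contains either an irregular particle, by \eqref{eq:irr}, or $R^3$ particles with $D_k\leq22R^2$.

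From any family $f^j$ of level $j$ we define, for $z\in Z_{j+1}$,
\begin{equation}\label{eq:rec}
\begin{split}
f^{j+1}_z(X)&=\min\{3t_{j+1},\dist(X,\mathcal C_z)\},\\
\mathcal C_z&=\{Y: f^j_{z'}(Y)\leq t_j\text{ for all }z'\in Z_j\cap B(z,\rho_{j+1}/2)\}.
\end{split}
\end{equation}
This is a family of level $j+1$, because $\rho_{j+1}/2+\rho_j+3t_{j+1}\leq\rho_{j+1}$. It measures how far one has to move the particles to repair all defects of level $j$ near $z$. The next lemma shows that local repairs can be combined. Grouping defects into separated islands, scale by scale, is an idea familiar from \cite{FS,Gacs}.

\begin{lemma}\label{lem:repair}
If $f^{j+1}_z(X)\leq2t_{j+1}$ for all $z\in Z_{j+1}$, then there is a configuration $\tilde X$ of the same particles with $f^j_z(\tilde X)\leq2t_j$ for all $z\in Z_j$.
\end{lemma}

\begin{proof}
We drop the index $j$. For each $y\in\R^3$, the assumption at a nearest point of $Z_{j+1}$ provides a configuration $Y=(y_k)$ with
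\begin{equation}\label{eq:Y}
|X-Y|\leq4t\leq\rho,\qquad f_z(Y)\leq t\quad\text{for }z\in Z\cap B(y,10^4\rho).
\end{equation}
Call $z\in Z$ bad if $f_z(X)>2t$. For a bad point in $B(y,10^4\rho)$, locality and the Lipschitz bound give
$$\sum_{x_k\in B(z,2\rho)}|x_k-y_k|^2>t^2 .$$
Hence this ball does not contain $16$ bad points with mutual distances at least $4\rho$.

Join two bad points if their distance is at most $300\rho$, and call the components \emph{islands}. An island $\Gamma$ lies within distance $9000\rho$ of each of its points $y$. Otherwise it would meet all the $16$ shells $600i\rho\leq|z-y|\leq(600i+300)\rho$, $0\leq i\leq15$.

For each island $\Gamma$ choose $y\in\Gamma$ and $Y$ as in \eqref{eq:Y}. Among the $16$ layers
$$\{x:8i\rho<\dist(x,\Gamma)\leq(8i+8)\rho\},\qquad 0\leq i\leq15,$$
there is one for which the sum of $|x_k-y_k|^2$ over the $x_k$ in the layer is at most $t^2$. With this $i$ let $U_\Gamma=\{x:\dist(x,\Gamma)\leq(8i+4)\rho\}$. These sets have mutual distances greater than $50\rho$. We obtain $\tilde X$ by replacing $x_k$ by $y_k$ whenever $x_k\in U_\Gamma$, for every $\Gamma$.

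Let $z\in Z$. If $B(z,2\rho)$ meets no $U_\Gamma$, then $z$ is not bad, and $f_z(\tilde X)=f_z(X)\leq2t$. If $B(z,2\rho)\subset U_\Gamma$, then $f_z(\tilde X)=f_z(Y)\leq t$. In the remaining case $B(z,2\rho)$ lies in the layer chosen for some $\Gamma$, so that $f_z(\tilde X)\leq f_z(Y)+t\leq2t$.
\end{proof}

From now on $f^j$ denotes the families generated by \eqref{eq:f0}. Because the thresholds $t_j$ grow geometrically, a defect of any level costs a fixed amount of energy.

\begin{lemma}\label{lem:energy}
There are universal values of $R$ and of $\beta>0$ with the following property. For given $N,M,L,j$ and $z\in Z_j$, and for small enough $\ell$,
$$K^\sharp\geq\Phi_*+4\beta^2$$
on states supported in $\{f^j_z\geq t_j/4\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:remove} and \ref{D2}, we have $K^\sharp\geq\Phi_*+cR^{-3}$ on states supported in one of the sets $\{f^0_{z_0}>0\}$, provided $R$ is large. This covers $j=0$.

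For $y\in Z_{i+1}$ consider the vector $u^y$ with components
$$u^y_{y'}=\min\{1,(2f^i_{y'}/t_i-1)_+\},\qquad y'\in Z_i\cap B(y,\rho_{i+1}/2).$$
The number of components is bounded by a universal constant. On the open set $\{f^{i+1}_y>0\}$ one of them equals $1$, by \eqref{eq:rec}. Hence $\chi^{i,y}=u^y/\max\{1,|u^y|\}$ is a unit vector on this set, and $|\nabla\chi^{i,y}|^2\leq Ct_i^{-2}$. With $z_j=z$, define
$$\chi_{z_{j-1},\dots,z_0}=\prod_{i=0}^{j-1}\chi^{i,z_{i+1}}_{z_i}.$$
This function is supported in $\{f^0_{z_0}\geq t_0/2\}$. On $\{f^j_z>0\}$ each vector $\chi^{i,z_{i+1}}$ has unit length wherever the factors of higher level are nonzero. Consequently $|\chi|=1$ on this set, the cross terms in $|\nabla\chi|^2$ vanish, and
\begin{equation}\label{eq:grad}
|\nabla\chi|^2\leq C\sum_{i\geq0}t_i^{-2}\leq CR^{-4}.
\end{equation}

We convolve $\chi$ with a narrow radial mollifier and normalize. In a neighborhood of $\{f^j_z\geq t_j/4\}$ this gives a smooth symmetric partition of unity that satisfies \eqref{eq:grad}, with each member supported in a set $\{f^0_{z_0}>0\}$. It does not depend on $\ell$, so $\cI_\chi\leq CR^{-4}+o(1)$ as $\ell\to0$, uniformly on the relevant configurations in $\Omega$. Now \eqref{eq:ims} gives the lower bound $\Phi_*+cR^{-3}-CR^{-4}-o(1)$, and it suffices to take $R$ large.
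\end{proof}

We keep this $R$ fixed, and constants may now depend on it. It remains to bound the cost of adding a pair.

\begin{lemma}\label{lem:insert}
There is a universal $\delta>0$ such that $\Phi(n+1,n+1)\leq\Phi(n,n)$ whenever $n+1\leq\delta L^3$.
\end{lemma}

\begin{proof}
Let $s$ be large, and let $\Psi$ be a normalized ground state of $K$ in the sector $(n,n)$. Let $\cN_z$ count the particles in $B(z,3s)$. If $\delta$ is small, depending on $s$, then averaging over $z$ shows that there is a ball $B(z,s)\subset\Omega$ with $\langle\Psi|\cN_z\Psi\rangle\leq1/2$. Let $\zeta(u)=\min\{1,(u-1)_+\}$ and $\chi=\prod_k\zeta(|x_k-z|/s)$. Then $\chi^2\geq1-\cN_z$ and $\cI_\chi\leq Cs^{-2}\cN_z$. By \eqref{eq:ims}, the normalized state $\chi\Psi/\|\chi\Psi\|$ has an energy at most $Cs^{-2}$ above that of $\Psi$. It has no particle in $B(z,s)$.

Let $\alpha$ be the kernel of $1/\eps$. By \eqref{eq:V}, the function $\alpha(x-y)$ solves the two-body equation $K\alpha=0$. We have $c\leq\|\alpha\|_2\leq C$ and $\||x|\alpha\|_2\leq C$. We multiply $\alpha(x-y)$ by $1-\zeta(4|\cdot-z|/s)$ in both variables and normalize. By \eqref{eq:ims} again, this gives a pair in $B(z,s/2)$ with energy at most $Cs^{-2}$. We add this pair to the previous state. The supports are separated, so the energies add up, and
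$$\Phi(n+1,n+1)\leq\Phi(n,n)+Cs^{-2}-2R^{-16}.$$
It suffices to take $s$ large.
\end{proof}

We can now prove Theorem~\ref{thm:gap}. Let $n\neq m$. Every configuration then has a charged cluster, so $\max_zf^0_z>2t_0$ everywhere, by \ref{D1}. Lemma~\ref{lem:repair} and induction show that $\max_zf^j_z>2t_j$ everywhere, for every $j$.

Choose $j$ with $\rho_j\geq L$. For a configuration in $\Omega$ the maximum is attained at a point $z\in B(0,\rho_{j+1}/2)$. The Lipschitz bound then gives $f^{j+1}_0\geq t_j=t_{j+1}/2$. Thus Lemma~\ref{lem:energy} applies to all states of the sector, and $\Phi(n,m)\geq\Phi_*+4\beta^2$ for small $\ell$.

There are only finitely many sectors, so for small $\ell$ the minimum $\Phi_*$ is attained at some $n=m\leq M$. By Lemma~\ref{lem:insert},
\begin{equation}\label{eq:final}
\Phi(N,M)\geq\Phi_*=\Phi(M,M)\geq\Phi(n,n)\qquad\text{for }M\leq n\leq N.
\end{equation}
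Now $\Phi(n,m)=E_\ell(n,m)+(1-R^{-16})(n+m)-R^{-4}|n-m|$. Averaging the cases $n=M$ and $n=N$ of \eqref{eq:final} gives \eqref{eq:gap1}, and the case $2n=N+M$ gives \eqref{eq:gap2}, both with $c=R^{-4}$.\qed

\section{Proof of Theorem~\ref{thm:decay}}

We keep the notation of Section~\ref{sec:gap}, with $M=N$. Let $\Psi$ be a normalized ground state. By \eqref{eq:final}, $K^\sharp\Psi=\Phi_*\Psi$ in $\Omega$ for small $\ell$. We first show that defects of high level are rare. Let $\cN_Q$ be the number of particles in $Q$.

\begin{lemma}\label{lem:agmon}
For all $j$, all $z\in Z_j$ and every unit cube $Q$, and for small $\ell$,
$$\langle\Psi|\cN_Q\Psi\rangle\leq C,\qquad \big\langle\Psi\big|\cN_Q\one(f^j_z>2t_j)\Psi\big\rangle\leq C\ee^{-2\beta t_j}.$$
\end{lemma}

\begin{proof}
If $Q$ contains three or more particles, then $D_k\leq2$ for all of them. Lemma~\ref{lem:remove} therefore gives $\cN_Q\leq C(K^\sharp-\Phi_*+1)$, which proves the first bound.

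For the second we use Agmon's method \cite{Agmon}. Let $f$ be a radial mollification of $f^j_z$ with $|f-f^j_z|\leq t_j/8$, and let $u=\cosh(\beta(f-t_j/2)_+)-1$. This function is continuously differentiable, and $|\nabla u|^2\leq\beta^2(2u^2+1)$. Lemma~\ref{lem:energy} and \eqref{eq:ims} give
$$4\beta^2\|u\Psi\|^2\leq\langle u\Psi|(K^\sharp-\Phi_*)u\Psi\rangle\leq2\beta^2\|u\Psi\|^2+\beta^2+o(1).$$
Hence $\langle u\Psi|\cN_Qu\Psi\rangle\leq C$. The claim follows since $u\geq c\,\ee^{\beta t_j}$ where $f^j_z>2t_j$.
\end{proof}

Next we show that a single particle cannot be moved far without producing such a defect. Let $x_0$ be the center of $Q$. Let $\mathcal B_j$ be the set of configurations with $f^j_z>2t_j$ for some $z\in Z_j$ with $|z-x_0|\leq11\rho_j$.

\begin{lemma}\label{lem:move}
Suppose that $X$ and $X'$ differ only in the position of particle $1$, with $x_1\in Q$ and $|x_1'-x_0|\geq30\rho_j$. Then $X\in\mathcal B_j$ or $X'\in\mathcal B_j$.
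\end{lemma}

\begin{proof}
Assume the contrary. Replace $f^0_z$ by $0$ for $|z-x_0|>10\rho_j$, and let $\hat f^i$ be the families generated by \eqref{eq:rec}. By induction, $\hat f^i_z\leq f^i_z$, and $\hat f^i_z=0$ for $|z-x_0|>10\rho_j+\rho_i$. Hence $\hat f^j_z\leq2t_j$ for all $z$, on both configurations. We apply Lemma~\ref{lem:repair} $j$ times to each of them. The particle at $x_1'$ is never seen by a detector and is never moved.

Let $b_j=1$ and $b_i=b_{i+1}+\rho_{i+1}$. We claim that the repairs can be chosen such that, at level $i$, particle $1$ of the first configuration is in $B(x_0,b_i)$, and every other particle either has the same position in both configurations or lies in $B(x_0,b_i)$ in both.

Suppose that this holds at level $i+1$. Then $\hat f^i_z$ takes the same value on both configurations if $|z-x_0|\geq b_{i+1}+\rho_i$. An island that has a point outside $B(x_0,b_{i+1}+2\cdot10^4\rho_i)$ is therefore an island for both. The two configurations agree near it, and we use the same repair for both. All other repairs only move particles within $B(x_0,b_i)$. This proves the claim.

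At level $0$ we have $b_0\leq3\rho_j$, and $f^0_z\leq2t_0$ for $|z-x_0|\leq10\rho_j$. By \ref{D1}, in both configurations the clusters that meet $B(x_0,4\rho_j)$ are uncharged and contained in $B(x_0,5\rho_j)$. After particle $1$ is deleted from the second configuration, the remaining clusters of the two configurations coincide. Hence the total values of $S$ agree. This is impossible, since the deletion has changed $S$ by one.
\end{proof}

Since $\|\gamma_\ell\|\leq1$, we may assume $\dist(Q,Q')\geq30\rho_0$. Let $j$ be the largest integer with $30\rho_j\leq\dist(Q,Q')$. For $x\in Q$ and $x'\in Q'$, Lemma~\ref{lem:move} gives
$$|\gamma_\ell(x,x')|\leq N\int|\Psi(x,Y)|\,|\Psi(x',Y)|\,\big(\one_{\mathcal B_j}(x,Y)+\one_{\mathcal B_j}(x',Y)\big)\dd Y .$$
The definition of $\mathcal B_j$ involves at most $C$ points $z$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:agmon}, with expectations taken in $\Psi$,
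$$\|\one_Q\gamma_\ell\one_{Q'}\|\leq\langle\cN_Q\one_{\mathcal B_j}\rangle^{1/2}\langle\cN_{Q'}\rangle^{1/2}+\langle\cN_Q\rangle^{1/2}\langle\cN_{Q'}\one_{\mathcal B_j}\rangle^{1/2}\leq C\ee^{-\beta t_j}.$$
Finally, $t_j\geq c\dist(Q,Q')^\theta$ with $\theta=\ln2/\ln(4\cdot10^4)>1/16$. This proves \eqref{eq:decay}.\qed

\section{Proof of Consequences~\ref{cor:eta} and \ref{cor:count}}
\label{sec:cons}

Let $e=\langle\Psi|K\Psi\rangle^{1/2}$. For two families of vectors we write $\xi\approx\xi'$ if $\|\xi-\xi'\|\leq Ce$. Such a relation is preserved when an operator depending on $x$, with uniformly bounded norm, is applied to both sides.

For an integer $m\geq1$, Mellin inversion gives
$$(1+\eps)^{-m}=\int_\R u_m(\tau)\,\eps^{-1/2+i\tau}\dd\tau,\qquad u_m(\tau)=\frac{\Gamma(\frac12-i\tau)\Gamma(m-\frac12+i\tau)}{2\pi\Gamma(m)},$$
and $\int|u_m|^2\cosh(\pi\tau)\dd\tau<\infty$. We integrate the first two vectors in \eqref{eq:sos} against $u_m$ and the last two against $\bar u_m$. By the Cauchy--Schwarz inequality,
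\begin{equation}\label{eq:rel}
\sa_{\eps G}\Psi\approx\tfrac12\sfb_G^*\eta,\qquad \sfb_{\eps G}\Psi\approx-\tfrac12\sa_G^*\eta,\qquad \sa_G\eta\approx0,\qquad \sfb_G\eta\approx0
\end{equation}
for every fixed real linear combination $G$ of the functions $(1+\eps)^{-m}$. For
$$G_s=(\eps+s^{-2})^{-1}=s\int_\R u_1(\tau)s^{2i\tau}\eps^{-1/2+i\tau}\dd\tau$$
the same relations hold with errors at most $Cse$. Note that $\|G_s\|_2\leq Cs^{1/2}$ and
\begin{equation}\label{eq:dec}
\sa=s^{-2}\sa_{G_s}+\sa_{\eps G_s}.
\end{equation}

\begin{proof}[Proof of Consequence~\ref{cor:eta}]
We show that there is an $r_0$ such that, uniformly in $a\geq1$ and $\ell\leq1$,
\begin{equation}\label{eq:unit}
\eta_{x+h}\approx\eta_x\quad\text{for }|h|\leq r_0,\qquad\Pi_{r_0}\eta\approx0 .
\end{equation}
The claim then follows by dilating all lengths by $\lambda=r_0/r\geq1$. This dilation replaces $e$ by $\lambda^{-1}e$, and it multiplies the norms in \eqref{eq:eta} by $\lambda^{-1/2}$.

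Let $G=(1+\eps)^{-3}$ and $F=\eps G$. The relations \eqref{eq:rel} apply to both functions, and the norms of $G$, $F$ and $\eps F$ in $L^2$ are bounded above and below. From \eqref{eq:rel} and the anticommutation relations we get
\begin{equation}\label{eq:two}
\sfb_G\sa_F\Psi\approx\tfrac12\sfb_G\sfb_G^*\eta\approx\tfrac12\|G\|_2^2\,\eta,\qquad
\sa_G\sa_F\Psi\approx-\tfrac12\sfb_G^*\sa_G\eta\approx0 .
\end{equation}
Put $y=x+h$ and $P=\sa_G(x)\sa_F(x)$. This operator commutes with all annihilation operators, and $P\Psi\approx0$. Applying $\sfb_G(y)\sa_F(y)$ gives $P\eta_y\approx0$. For $W\in\{F,G\}$, applying $\sfb_{\eps W}(y)$ instead gives $P\sa_W^*(y)\eta_y\approx0$. Therefore
$$[P,\sa_W^*(y)]\eta_y=(FW)(h)\,\sa_G(x)\eta_y-(GW)(h)\,\sa_F(x)\eta_y\approx0 ,$$
where $(FW)(h)$ is the kernel of the multiplier $FW$.

These are two linear relations for $\sa_G(x)\eta_y$ and $\sa_F(x)\eta_y$. At $h=0$ their determinant is, up to sign, the Gram determinant of $F$ and $G$. It is uniformly positive, since $G\geq c$ for $|k|\leq3$, and the values of $F/G=\eps$ on $\{|k|\leq1/2\}$ and on $\{2\leq|k|\leq3\}$ differ by at least $1$. The coefficients are uniformly Lipschitz in $h$, because $\int|k|(F^2+G^2)\dd k\leq C$. Hence there is an $r_0$ such that, for $|h|\leq r_0$,
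\begin{equation}\label{eq:three}
\sa_F(x)\eta_y\approx0,\qquad\sfb_F(x)\eta_y\approx0,\qquad (FG)(h)\geq c .
\end{equation}
The second relation follows by exchanging the two species.

We now evaluate $\sfb_F(x)\sa_F(y)\Psi=-\sa_F(y)\sfb_F(x)\Psi$ in both orders. By \eqref{eq:rel} and \eqref{eq:three},
\begin{align*}
\sfb_F(x)\sa_F(y)\Psi&\approx\tfrac12\sfb_F(x)\sfb_G^*(y)\eta_y\approx\tfrac12(FG)(h)\,\eta_y,\\
-\sa_F(y)\sfb_F(x)\Psi&\approx\tfrac12\sa_F(y)\sa_G^*(x)\eta_x\approx\tfrac12(FG)(h)\,\eta_x .
\end{align*}
This proves the first part of \eqref{eq:unit}.

For the second part we use \eqref{eq:dec} with $s=1$, and we note that
\begin{align*}
\sa_F(x)\sa_{\eps G_1}(y)\Psi&\approx-\tfrac12\sfb_{G_1}^*(y)\sa_F(x)\eta_y\approx0,\\
\sa_{G_1}(y)\sa_F(x)\Psi&\approx-\tfrac12\sfb_G^*(x)\sa_{G_1}(y)\eta_x\approx-\tfrac12\sfb_G^*(x)\sa_{G_1}(y)\eta_y\approx0 .
\end{align*}
Thus $\sa(y)\sa_F(x)\Psi\approx0$. Since
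\begin{equation}\label{eq:Pi}
\Pi_r(x)\leq\int_{|h|\leq r}\sa^*(x+h)\sa(x+h)\dd h ,
\end{equation}
we obtain $\Pi_{r_0}\sfb_G\sa_F\Psi\approx0$. By \eqref{eq:two} this means $\Pi_{r_0}\eta\approx0$.
\end{proof}

\begin{proof}[Proof of Consequence~\ref{cor:count}]
Now $a=1$. Consequence~\ref{cor:eta} and the triangle inequality give
\begin{equation}\label{eq:shift}
\|\eta_{\cdot+h}-\eta\|\leq C(1+|h|)e\qquad\text{for all }h\in\ell\Z^3 .
\end{equation}
The kernel $\alpha$ of $1/\eps$ is positive. Differentiating its symbol shows that $\int\alpha=1$, $\int|x|^2\alpha=6$ and $\||x|^8\alpha\|_2\leq C$. We have $1=(1+1/\eps)\,\eps G_1$, and hence, by \eqref{eq:rel} and \eqref{eq:shift},
\begin{equation}\label{eq:master}
\sa(x)\Psi\approx\tfrac12\sfb_{G_1}^*(x)\eta_x+\tfrac12\int\alpha(x-y)\,\sfb_{G_1}^*(y)\eta_y\dd y\approx\tfrac12\sfb_{1/\eps}^*(x)\eta_x .
\end{equation}

(ii) Let $\Pi'(x)$ project onto configurations with no down particle within distance $r$ of $x$. The expected number of up particles counted by $\mathcal L(r)$ is $\|\Pi'\sa\Psi\|^2$. In $\Pi'\sfb_{1/\eps}^*$ only the part of $\alpha$ outside the ball of radius $r$ contributes, so this operator has norm at most $Cr^{-8}$. By \eqref{eq:two}, $\|\eta\|\leq C(e+\langle\Psi|\cN\Psi\rangle^{1/2})$. The claim thus follows from \eqref{eq:master} and the symmetry between the species.

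(i) Let $\mathcal P(r)$ be the number of particles that have another particle of the same spin within distance $r$. Any three particles include two of the same spin. So if $D_k\leq r$, there is a particle counted by $\mathcal P(2r)$ within distance $r$ of $x_k$. A ball of radius $r$ contains at most two particles that are not counted by $\mathcal P(2r)$. Hence $\mathcal T(r)\leq3\mathcal P(2r)$. By the symmetry between the species it remains to prove that
\begin{equation}\label{eq:goal}
\|\Pi_r\sa\Psi\|\leq C(r^{3/5}+r^{3/2})\,e .
\end{equation}

First let $r\geq r_0$. For $s\in\ell\mathbb N$ put $J(s)=\|\Pi_{[0,s)^3}\eta\|$. A cube of side $2s$ is the union of eight cubes of side $s$, and $\Pi_{U\cup U'}\leq\Pi_U+\Pi_{U'}$. By \eqref{eq:shift},
$$J(2s)\leq2^{3/2}\big(J(s)+C(1+s)e\big).$$
We start from a value $s_0\in[r_0/4,r_0/2]$, for which $J(s_0)\leq Ce$ by \eqref{eq:eta}. Iteration gives $J(s)\leq Cs^{3/2}e$ for $s=2^is_0$. Using \eqref{eq:shift} once more, we find $\|\Pi_r\eta\|\leq Cr^{3/2}e$. Since $\Pi_r$ commutes with $\sfb^*$, the bound \eqref{eq:goal} follows from \eqref{eq:master}.

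For $r<\ell$ the left side of \eqref{eq:goal} vanishes. For $\ell\leq r\leq r_0$ we use \eqref{eq:dec} with $s=r^{3/5}$. By \eqref{eq:rel} for $G_s$, and by \eqref{eq:eta},
$$\|\Pi_r\sa_{\eps G_s}\Psi\|\leq Cse+Cs^{1/2}\|\Pi_r\eta\|\leq Cse .$$
For $|h|\leq r$, the relations \eqref{eq:master}, \eqref{eq:shift} and \eqref{eq:rel} give
$$\|\sa_{G_s}(x)\sa(x+h)\Psi\|\leq Cs^{1/2}e+C\|\sa_{G_s}(x)\eta_{x+h}\|\leq Cs^{1/2}e .$$
With \eqref{eq:Pi} this yields $s^{-2}\|\Pi_r\sa_{G_s}\Psi\|\leq C(r/s)^{3/2}e=Cr^{3/5}e$. This proves \eqref{eq:goal}.
\end{proof}

\end{document}
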